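\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\title[Operators of mixed homogeneity]{Singular parts and relaxation for differential operators of mixed homogeneity via averaging over translations}
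\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a structure theorem for the singular part of a measure that solves a linear PDE system in which different derivatives carry different weights. The theorem holds on every graded group and for Borel coefficients, and on $\R^d$ the resulting cone of singular directions is optimal. It gives the exact form of Alberti's Rank-One Theorem for functions of mixed smoothness, and the absolute continuity of signed solutions to parabolic and kinetic Fokker--Planck equations. We also prove the relaxation formula of Ambrosio--Dal Maso and Fonseca--M\"uller, Cantor part included, for linear growth functionals of $\Bc u$, where $\Bc$ is any differential operator with constant coefficients. No homogeneity, ellipticity or rank condition is imposed on $\Bc$. In both proofs the blow-up at singular points is replaced by an average of translates.
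\end{abstract}

\maketitle

\section{Introduction}

A vector measure that solves a linear system of partial differential equations cannot concentrate in arbitrary directions. The basic instance is Alberti's Rank-One Theorem~\cite{Al} for the gradient of a $\BV$-function. De Philippis and Rindler~\cite{DR} showed that, for any system with constant coefficients, the polar of the singular part lies in the wave cone of the highest-order part of the system. Recently, De Philippis, Gervani, Massaccesi and Vittone~\cite{DGMV} proved a theorem of this type in Carnot groups, with hypoellipticity in place of ellipticity.

A main application of such results is to integral functionals with linear growth. Their relaxation in $\BV$ was identified by Ambrosio and Dal Maso~\cite{AD} and by Fonseca and M\"uller~\cite{FM}. Lower semicontinuity and relaxation theorems are now also known for the symmetrized gradient~\cite{Ri}, for complex-elliptic operators~\cite{BDG}, and under differential constraints of constant rank~\cite{ADR}.

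These results leave open the case of operators of \emph{mixed homogeneity}, in which derivatives of different orders have equal strength. The simplest example is $(\partial_t u, D_x^2 u)$. For the heat operator the wave cone of~\cite{DR} is the whole space, since $\partial_t$ is discarded as a term of lower order, and neither the parabolic nor the kinetic scaling comes from a Carnot group. On the variational side, lower semicontinuity in spaces of mixed smoothness was studied by Prosinski~\cite{Pr} for growth exponents $p>1$. The corresponding convexity notions at $p=1$ appear in~\cite{KSW}, under a parity restriction on the derivatives. To our knowledge, neither a rank-one theorem nor a linear growth relaxation theorem has been available in this setting. We prove both here.

Let $G$ be a graded group, identified with $\R^d$, and let $X_1,\ldots,X_d$ be a basis of left-invariant vector fields of degrees $a_1,\ldots,a_d \in \N$ (see Section~\ref{sc:setup}). The monomial $X^\alpha$ has degree $[\alpha] := \sum_l a_l\alpha_l$. The reader may think of $G=(\R^d,+)$ and $X_l=\partial_l$, with arbitrary weights $a_l$. We say that left-invariant operators $P_1,\ldots,P_J$ have a \textbf{common null vector} if there are a non-trivial irreducible unitary representation $\pi$ of $G$ and a smooth vector $w\neq0$ with $\pi(P_j)w=0$ for all $j$. For $G=(\R^d,+)$ this means that the symbols of the $P_j$ have a common zero $\xi\in\R^d\setminus\{0\}$.

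\begin{theorem}[Structure of the singular part]\label{thm:structure}
Let $\Omega\subset G$ be open and let $\mu$ be an $\R^n$-valued Radon measure on $\Omega$ such that
\begin{equation}\label{eq:system}
  \sum_{[\alpha]\le m_j} X^\alpha (A_{j,\alpha}\cdot\mu)
  = \sum_{[\alpha]\le m_j} X^\alpha\sigma_{j,\alpha},
  \qquad j=1,\ldots,J,
\end{equation}
in the sense of distributions. Here $m_j\in\N$, and
\begin{itemize}
\item[(i)] $A_{j,\alpha}\colon\Omega\to\R^n$ is Borel and locally $|\mu|$-integrable,
\item[(ii)] $\sigma_{j,\alpha}$ is a real Radon measure, which is absolutely continuous if $[\alpha]=m_j$.
\end{itemize}
Let $\Lambda(x)$ be the set of all $v\in\R^n$ for which the operators
\[
  \sum_{[\alpha]=m_j}\bigl(A_{j,\alpha}(x)\cdot v\bigr)X^\alpha,
  \qquad j=1,\ldots,J,
\]
have a common null vector. Then
\[
  \frac{\di\mu}{\di|\mu|}(x)\in\Lambda(x)
  \qquad\text{for $|\mu^s|$-a.e.\ $x\in\Omega$.}
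\]
\end{theorem}

For $G=(\R^d,+)$ and $a_1=\dots=a_d=1$ this is the theorem of~\cite{DR}, and Carnot groups are the setting of~\cite{DGMV}. The new case is that of gradings which are not generated by the vector fields of degree one. For every choice of weights on $(\R^d,+)$ and every system with constant coefficients, each direction in $\Lambda$ does occur, see Proposition~\ref{prop:optimal}.

A first consequence concerns Fokker--Planck equations.

\begin{corollary}\label{cor:FP}
Let the Lie algebra of $G$ be generated by $Y_1,\ldots,Y_r$ of degree one and $Y_0$ of degree two. Let $\mu$ be a signed Radon measure on $\Omega$ with
\[
  Y_0\mu=\sum_{i,k=1}^r Y_iY_k(a^{ik}\mu)+\sum_{i=1}^r Y_i(b^i\mu)+c\mu,
\]
where the coefficients are Borel and locally $|\mu|$-integrable, and $(a^{ik})$ is symmetric and positive definite $|\mu|$-almost everywhere. Then $\mu$ is absolutely continuous.
\end{corollary}

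This covers the parabolic case $Y_0=\partial_t$, $Y_i=\partial_{x_i}$ and the kinetic case $Y_0=\partial_t+v\cdot\nabla_x$, $Y_i=\partial_{v_i}$. For \emph{non-negative} solutions of the parabolic equation the result is due to Bogachev, Krylov and R\"ockner~\cite{BKR}. For signed solutions, the theory in~\cite{BKR,BKRS} requires some regularity of $(a^{ik})$.

Next, fix orders $k_1,\ldots,k_d\in\N$, let $m$ be a common multiple of them, and put $a_l:=m/k_l$. The \textbf{mixed gradient} of a map $u$ is $\nabla_a u:=(\partial^\alpha u)_{[\alpha]=m}$.

\begin{theorem}[Rank-one theorem for mixed smoothness]\label{thm:rankone}
Let $\Lambda_a$ be the set of all real arrays $v=(v_\alpha)_{[\alpha]=m}$, $v_\alpha\in\R^n$, of the form
\[
  v_\alpha=(\mathrm{i}\xi)^\alpha b
  \qquad\text{with $\xi\in\R^d$, $b\in\C^n$.}
\]
If $u\in L^1_\loc(\Omega;\R^n)$ and $\nabla_a u$ is a Radon measure, then the polar of its singular part takes values in $\Lambda_a$. Conversely, for every $v\in\Lambda_a\setminus\{0\}$ there is such a map $u$ with $(\nabla_a u)^s=v\nu$ for a singular scalar measure $\nu\neq0$.
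\end{theorem}

Because $v$ must be real, this is more restrictive than a rank-one condition. For example, if $\partial_t u$ and $D_x^2u$ are measures, then their singular parts are \emph{mutually singular}. If $\partial_1^2u$, $\partial_1\partial_2^2u$ and $\partial_2^4u$ are measures in the plane, then the second one is absolutely continuous.

For other operators the range of the symbol need not predict the singular directions. We show in Section~\ref{ssc:example} that $\partial_t u$ and $\partial_x\partial_y u$ can have the same non-zero singular part, although one symbol is imaginary and the other is real.

The relaxation formula nevertheless holds for all operators. Let $\Bc=\sum_\alpha B_\alpha\partial^\alpha$ be any differential operator with constant real coefficients, taking $\R^n$-valued maps to maps with values in a Euclidean space $V$. Define the operators $\Bc^{(\alpha)}$ by the Leibniz formula
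\begin{equation}\label{eq:leibniz}
  \Bc(\chi u)=\chi\,\Bc u+\sum_{\alpha\neq0}\frac{\partial^\alpha\chi}{\alpha!}\,\Bc^{(\alpha)}u .
\end{equation}
We call $u$ and the $\Bc^{(\alpha)}u$, $\alpha\ne0$, the \textbf{lower-order terms} of $u$, and write $\|u\|_*$ for the sum of their $L^1$-norms. The space $\BV^\Bc(\Omega)$ consists of all $u$ such that the lower-order terms are locally integrable and $\Bc u=\Bc^\ac u\,\Lc^d+\Bc^su$ is a finite measure on $\Omega$. By $u_j\to u$ we mean that the lower-order terms converge in $L^1_\loc(\Omega)$. For operators of first order this is $L^1_\loc$-convergence of $u_j$. The same is true for $\Bc=\nabla_a$ if the measures $\nabla_au_j$ are bounded (Lemma~\ref{lem:lower_order}).

For $f\colon V\to[0,\infty)$ and $\T^d:=\R^d/\Z^d$ we set
\[
  \Qc f(z):=\lim_{\eps\downarrow0}\ \inf\Bigl\{\int_{\T^d}f(z+\Bc\varphi)\dd x
  \;:\; \varphi\in C^\infty(\T^d;\R^n),\ \|\varphi\|_*\le\eps\Bigr\}.
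\]
The upper recession function of $h\colon V\to\R$ is $h^\#(z):=\limsup_{t\to\infty}h(tz)/t$. We call $\Bc$ \textbf{quasi-homogeneous} if, for some weights $a_l\in\N$, all its monomials have the same degree $m\ge1$. In that case the constraint $\|\varphi\|_*\le\eps$ can be dropped, and $\Qc f$ is the usual quasiconvex envelope.

\begin{theorem}[Relaxation]\label{thm:relax}
Let $\Omega\subset\R^d$ be bounded and open, and let $f\colon V\to[0,\infty)$ satisfy the following assumptions:
\begin{itemize}
\item[(i)] $f$ is Lipschitz continuous,
\item[(ii)] $f(z)\ge c|z|-C$ for some $c,C>0$ and all $z\in V$,
\item[(iii)] $f^\infty(z):=\lim_{t\to\infty}f(tz)/t$ exists for all $z\in V$, or $\Bc$ is quasi-homogeneous.
\end{itemize}
Then, for every $u\in\BV^\Bc(\Omega)$, the relaxed functional
\[
  \overline{\Fc}(u):=\inf\Bigl\{\liminf_{j\to\infty}\int_\Omega f(\Bc u_j)\dd x
  \;:\; u_j\in\BV^\Bc(\Omega),\ \Bc^su_j=0,\ u_j\to u\Bigr\}
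\]
is given by
\begin{equation}\label{eq:relax}
  \overline{\Fc}(u)=\int_\Omega\Qc f(\Bc^\ac u)\dd x
  +\int_\Omega(\Qc f)^\#\Bigl(\frac{\di\Bc^su}{\di|\Bc^su|}\Bigr)\dd|\Bc^su| .
\end{equation}
\end{theorem}

The usual route to a formula like~\eqref{eq:relax} is to blow up at a singular point and locate the polar in the wave cone. One then uses the shape of the blow-up or, as in~\cite{ADR}, the convexity theorem of Kirchheim and Kristensen~\cite{KK}. Rindler~\cite{Ri} avoided a structure theorem by finding blow-ups that can be glued periodically. A general operator $\Bc$ has no scaling, so we cannot blow up at all.

Our proofs use translations instead. If one averages many generic translates of a measure, its absolutely continuous part converges in norm, while the copies of its singular part stay mutually singular. The errors caused by a cut-off are of lower order, hence integrable functions, and so they are averaged out however large they are. In Theorem~\ref{thm:structure} this yields functions that tend to zero in measure but keep their mass, which contradicts a weak $L^1$-estimate. In Theorem~\ref{thm:relax} it yields admissible test fields for $\Qc f$.

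Playing a weak $L^1$-estimate for singular integrals against positivity is the mechanism of~\cite{DR}. Convergence in measure has also long been used in theorems of F.\ and M.\ Riesz type, see~\cite{Go}, and the superposition of random translates is familiar from Stein's work on weak-type inequalities~\cite{St61}. At regular points we follow the method of Fonseca and M\"uller~\cite{FM}, with a tiling in place of their rescaling.

Section~\ref{sc:setup} collects notation and the results that we quote. Section~\ref{sc:averaging} contains the averaging argument, and Section~\ref{sc:structure} the proof of the structure theorem and its applications. In Section~\ref{sc:examples} we construct singular measures with a prescribed polar. Theorem~\ref{thm:relax} is proved in Section~\ref{sc:relax}, and Section~\ref{sc:remarks} lists what remains open.

\section{Setup and auxiliary results}\label{sc:setup}

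\subsection{Measures}\label{ssc:measures}

We refer to~\cite{AFP} for the Besicovitch Differentiation Theorem and the Reshetnyak Continuity Theorem. The ball $B(x,r)$ is always open and Euclidean. We write $\mu=\mu^\ac+\mu^s$ for the decomposition with respect to Lebesgue measure $\Lc^d$. The quasi-norm
\[
  \|g\|_{L^{1,\infty}(E)}:=\sup_{t>0}\,t\,\bigl|\{x\in E:|g(x)|>t\}\bigr|
\]
satisfies the triangle inequality up to a factor $2$, and it is lower semicontinuous under convergence in measure.

Mollifications of a finite singular measure tend to zero in measure. Indeed, up to a remainder of arbitrarily small mass, the measure is carried by a compact null set, and the mollifications of that part are supported in shrinking neighborhoods of this set.

\subsection{Graded groups}

A \textbf{graded group} is a connected and simply connected Lie group whose Lie algebra is a direct sum $\bigoplus_{k\in\N}\mathfrak g_k$ with $[\mathfrak g_k,\mathfrak g_l]\subset\mathfrak g_{k+l}$. We choose a basis with $X_l\in\mathfrak g_{a_l}$ and use exponential coordinates. Then $\Lc^d$ is invariant under left and right translations and under inversion. The dilations $\delta_rx:=(r^{a_1}x_1,\ldots,r^{a_d}x_d)$ are automorphisms, and we put $q:=a_1+\dots+a_d$.

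A \textbf{homogeneous operator} of degree $m$ is a real linear combination of the monomials $X^\alpha=X_1^{\alpha_1}\cdots X_d^{\alpha_d}$ with $[\alpha]=m$. Products and transposes of homogeneous operators are homogeneous. Convolution is defined by $(\omega*g)(x):=\int g(y^{-1}x)\dd\omega(y)$, so that $X^\alpha(\omega*g)=\omega*X^\alpha g$. A \textbf{singular kernel} is a distribution that is homogeneous of degree $-q$ and smooth away from the origin.

We quote three standard results.
\begin{itemize}
\item[(G1)] If $L$ is homogeneous and $\pi(L)$ is injective on smooth vectors for every non-trivial irreducible unitary representation $\pi$, then $L$ is hypoelliptic~\cite{HN}.
\item[(G2)] If $L=L^t$ is hypoelliptic and homogeneous of degree $m$, then it has a fundamental solution $\kappa=\kappa_0+p\log|\cdot|_G$. Here $\kappa_0$ is homogeneous of degree $m-q$ and smooth away from the origin, $p$ is a polynomial which is homogeneous of degree $m-q$ (so $p=0$ if $m<q$), and $|\cdot|_G$ is a homogeneous quasi-norm which is smooth away from the origin. This is due to Folland and Geller, see~\cite[Section~3.2]{FR}.
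\item[(G3)] If $K$ is a singular kernel, then $\|\varphi*K\|_{L^{1,\infty}(G)}\le C_K\|\varphi\|_{L^1(G)}$ for all $\varphi\in C_c^\infty(G)$, see~\cite[Chapter~6]{FS} and~\cite[Chapters~I and~XIII]{St93}.
\end{itemize}

\begin{lemma}\label{lem:inverse}
Let $P_1,\ldots,P_J$ be homogeneous operators of degrees $m_j\ge1$ without a common null vector. Then there are distributions $K_{j,\alpha}$, $[\alpha]\le m_j$, with the following properties:
\begin{itemize}
\item[(i)] $K_{j,\alpha}$ is a singular kernel if $[\alpha]=m_j$, and is locally integrable if $[\alpha]<m_j$.
\item[(ii)] If compactly supported measures $\nu,\omega_{j,\alpha}$ satisfy $P_j\nu=\sum_{[\alpha]\le m_j}X^\alpha\omega_{j,\alpha}$ for all $j$, then $\nu=\sum_{j,\alpha}\omega_{j,\alpha}*K_{j,\alpha}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $M$ be a common multiple of the $m_j$ and write
\[
  L:=\sum_j(P_j^tP_j)^{M/m_j}=\sum_jR_jP_j,
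\]
where $R_j$ is homogeneous of degree $2M-m_j$. The operators $T_j:=\pi(P_j^tP_j)$ and their powers are symmetric and non-negative on smooth vectors. So $\pi(L)w=0$ implies $T_j^{M/m_j}w=0$ for all $j$. Since $\|T_j^{k-1}w\|^2=\langle T_j^kw,T_j^{k-2}w\rangle$ for $k\ge2$, we get $T_jw=0$, then $\pi(P_j)w=0$, and finally $w=0$. By (G1) and (G2), $L=L^t$ has a fundamental solution $\kappa=\kappa_0+p\log|\cdot|_G$.

Put $D_{j,\alpha}:=(R_jX^\alpha)^t$ and $K_{j,\alpha}(x):=(D_{j,\alpha}\kappa)(x^{-1})$. For $\varphi\in C_c^\infty(G)$ we have $\varphi=L(\varphi*\kappa)$, and therefore
\[
  \langle\nu,\varphi\rangle=\langle L\nu,\varphi*\kappa\rangle
  =\sum_{j,\alpha}\langle\omega_{j,\alpha},\varphi*D_{j,\alpha}\kappa\rangle
  =\sum_{j,\alpha}\langle\omega_{j,\alpha}*K_{j,\alpha},\varphi\rangle .
\]
This is~(ii).

From $\kappa\circ\delta_r=r^{2M-q}(\kappa+p\log r)$ we see that $D_{j,\alpha}\kappa-(D_{j,\alpha}p)\log|\cdot|_G$ is homogeneous of degree $m_j-[\alpha]-q$. It is also smooth away from the origin. If $[\alpha]<m_j$, this degree exceeds $-q$, so the distribution is a locally integrable function. If $[\alpha]=m_j$, then $D_{j,\alpha}$ has degree $2M$ and annihilates $p$. This proves~(i).
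\end{proof}

\subsection{The spaces $\BV^\Bc$}

The symbol of $\Bc^{(\alpha)}$ is the $\alpha$th derivative of the polynomial $\zeta\mapsto\sum_\beta B_\beta\zeta^\beta$. Hence $(\Bc^{(\alpha)})^{(\beta)}=\Bc^{(\alpha+\beta)}$, and~\eqref{eq:leibniz} gives
\begin{equation}\label{eq:cutoff}
  \|\chi u\|_*+\|\Bc(\chi u)-\chi\Bc u\|_{L^1}\le C_\chi\|u\|_{*,\,\supp\chi}
  \qquad\text{for $\chi\in C_c^\infty$.}
\end{equation}
The norms on the right are taken over $\supp\chi$.

For mixed gradients the lower-order terms are controlled automatically. This follows from a classical integral representation, see~\cite{BIN}, which we recall.

\begin{lemma}\label{lem:lower_order}
Let $u_j\to u$ in $L^1_\loc(\Omega;\R^n)$ and $\sup_j|\nabla_au_j|(\Omega)<\infty$. If $[\beta]<m$, then $\partial^\beta u_j$ and $\partial^\beta u$ are locally integrable and $\partial^\beta u_j\to\partial^\beta u$ in $L^1_\loc$.
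\end{lemma}

\begin{proof}
Let $\rho(x)=\prod_l\rho^l(x_l)$, where $\rho^l\in C_c^\infty(\R)$ has integral one and vanishing moments of orders $1,\ldots,k_l-1$. The moments of $(s\rho^l(s))'$ of orders $0,\ldots,k_l-1$ vanish. So $-a_l\partial_l(x_l\rho)=\partial_l^{k_l}\psi^l$ for some $\psi^l\in C_c^\infty(\R^d)$. With $\rho_r:=r^{-q}\rho\circ\delta_{1/r}$, and likewise for $\psi^l_r$, we obtain $\partial_r\rho_r=r^{m-1}\sum_l\partial_l^{k_l}\psi_r^l$. Thus, on any compact subset of $\Omega$ and for small $R>0$,
\[
  \partial^\beta u_j=\partial^\beta\rho_R*u_j-\sum_lK_l*\partial_l^{k_l}u_j,
  \qquad K_l:=\int_0^Rr^{m-1}\partial^\beta\psi_r^l\dd r,
\]
and the same holds for $u$. Since $\|\partial^\beta\psi_r^l\|_{L^1}=Cr^{-[\beta]}$, the kernels $K_l$ are integrable. The measures $\partial_l^{k_l}u_j$ are bounded and converge weakly*. Approximating $K_l$ in $L^1$ by test functions gives the claim.
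\end{proof}

\subsection{The envelope}

From now on $f$ is as in Theorem~\ref{thm:relax}, and $\ell$ is its Lipschitz constant. Then $0\le\Qc f\le f$, the functions $\Qc f$ and $(\Qc f)^\#$ are $\ell$-Lipschitz, and $(\Qc f)^\#$ is positively $1$-homogeneous.

By a \textbf{test field} we mean a map $\varphi$ on $\T^d$ with $\|\varphi\|_*<\infty$ and $\Bc\varphi\in L^1$. Mollification and the definition of $\Qc f$ show that
\begin{equation}\label{eq:Qtest}
  \Qc f(z)\le\liminf_{j\to\infty}\int_{\T^d}f(z+\Bc\varphi_j)\dd x
\end{equation}
for all test fields with $\|\varphi_j\|_*\to0$. For each $z$ there is a smooth sequence of this kind along which the integrals converge to $\Qc f(z)$.

Let $\Bc$ be quasi-homogeneous and let $\varphi$ be any test field. Then $\varphi_j:=j^{-m}\varphi\circ\delta_j$ satisfies $\Bc\varphi_j=(\Bc\varphi)\circ\delta_j$ and $\|\varphi_j\|_*\le\|\varphi\|_*/j$. Hence
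\begin{equation}\label{eq:Qhom}
  \Qc f(z)=\inf_\varphi\int_{\T^d}f(z+\Bc\varphi)\dd x
  \qquad\text{if $\Bc$ is quasi-homogeneous.}
\end{equation}

The next lemma is the only place where assumption~(iii) is used.

\begin{lemma}\label{lem:recession}
If $z\in V$ and $\varphi_N$, $N\in\N$, are test fields with $\|\varphi_N\|_*=o(N)$, then
\[
  (\Qc f)^\#(z)\le I:=\limsup_{N\to\infty}\frac1N\int_{\T^d}f(Nz+\Bc\varphi_N)\dd x .
\]
\end{lemma}

\begin{proof}
Since $\Qc f$ is Lipschitz, $(\Qc f)^\#(z)$ can be computed along the integers. So for quasi-homogeneous $\Bc$ the claim follows from~\eqref{eq:Qhom}.

Now assume that $f^\infty$ exists. By (i) and (ii), for every $\eps\in(0,1)$ there is $C_\eps$ with $f\le(1+\eps)f^\infty+C_\eps$ and $f^\infty\le(1+\eps)f+C_\eps$. Consequently,
\[
  f(sw)\le(1+\eps)^2sf(w)+3C_\eps
  \qquad\text{for $0<s\le1$, $w\in V$.}
\]
Fix $t>0$ and apply~\eqref{eq:Qtest} at $tz$ to the fields $t\varphi_N/N$. With $s=t/N$ we get $\Qc f(tz)\le(1+\eps)^2tI+3C_\eps$. Divide by $t$, let $t\to\infty$, and then let $\eps\downarrow0$.
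\end{proof}

\section{Averaging over translations}\label{sc:averaging}

We first show that generic translates average integrable functions and separate singular measures. We write $\tau_y$ for left translation by $y$, so $(\tau_yg)(x)=g(y^{-1}x)$ and $(\tau_y\lambda)(A)=\lambda(y^{-1}A)$.

\begin{lemma}\label{lem:translates}
Let $G$ be a graded group or $\T^d$, and let $\vartheta$ be a compactly supported probability density on $G$. Let $g\in L^1_\loc(G;\R^k)$, let $E\subset G$ be compact, and let $\lambda$ be a finite positive singular measure. Then for every $N\in\N$ one can choose points $y_1,\ldots,y_N$ such that
\begin{itemize}
\item[(i)] $\frac1N\sum_{i=1}^N\tau_{y_i}g\to\vartheta*g$ in $L^1(E)$ as $N\to\infty$,
\item[(ii)] the measures $\tau_{y_1}\lambda,\ldots,\tau_{y_N}\lambda$ are mutually singular.
\end{itemize}
\end{lemma}

\begin{proof}
Let the $y_i$ be independent with density $\vartheta$, and let $e_N$ be the expected $L^1(E)$-distance in~(i). Only the values of $g$ on a compact set matter, so we may assume $g\in L^1(G)$. If $g$ is bounded, a variance computation at each point gives $e_N\le|E|\,\|g\|_\infty N^{-1/2}$. Both averaging operators are contractions on $L^1(G)$, so $e_N\to0$ for all $g$ by approximation.

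Let $Z$ be a Borel null set carrying $\lambda$. By Fubini's Theorem,
\[
  \int\lambda(yZ)\dd y=\int|xZ^{-1}|\dd\lambda(x)=0 .
\]
For $i\ne i'$ the law of $y_i^{-1}y_{i'}$ is absolutely continuous. Hence $(\tau_{y_i}\lambda)(y_{i'}Z)=0$ almost surely, which gives~(ii). We select a sample for which~(ii) holds and the distance in~(i) is at most $e_N$.
\end{proof}

In the following estimate nothing is assumed about the size of the remainder $g$.

\begin{proposition}\label{prop:mass}
Let $K_1,\ldots,K_k$ be singular kernels on a graded group $G$, and let $U\subset G$ be compact. There is a constant $C$ with the following property. If a positive singular measure $\nu$ and real measures $\omega_1,\ldots,\omega_k$ are supported in $U$, and
\[
  g:=\nu-\sum_l\omega_l*K_l\in L^1_\loc(G),
\]
then $\nu(G)\le C\sum_l|\omega_l|(G)$.
\end{proposition}

\begin{proof}
Put $W:=\sum_l|\omega_l|(G)$ and let $E$ be the closed unit ball. Choose a probability density $\vartheta\in C_c^\infty(G)$ with $\vartheta\ge c_0>0$ on $EU^{-1}$. Then
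\begin{equation}\label{eq:theta_nu}
  (\vartheta*\nu)(x)=\int\vartheta(xy^{-1})\dd\nu(y)\ge c_0\,\nu(G)
  \qquad\text{for $x\in E$.}
\end{equation}
For every probability density $\rho\in C_c^\infty(G)$ we have $\rho*\nu-\rho*g=\sum_l(\rho*\omega_l)*K_l$. So (G3) gives
\begin{equation}\label{eq:weak}
  \|\rho*\nu-\rho*g\|_{L^{1,\infty}(E)}\le C_0W,
\end{equation}
where $C_0$ depends only on the kernels.

Let $\gamma_N$ be the uniform probability measure on the points $y_1,\ldots,y_N$ from Lemma~\ref{lem:translates}, and let $(\rho_\eps)$ be mollifiers. We apply~\eqref{eq:weak} with $\rho=\rho_\eps*\gamma_N$ and let $\eps\downarrow0$. The measure $\gamma_N*\nu$ is singular, so $\rho*\nu\to0$ in measure, whereas $\rho*g\to\gamma_N*g$ in $L^1(E)$. Hence $\|\gamma_N*g\|_{L^{1,\infty}(E)}\le C_0W$. Letting $N\to\infty$, we obtain
\[
  \|\vartheta*g\|_{L^{1,\infty}(E)}\le C_0W .
\]
Together with~\eqref{eq:weak} for $\rho=\vartheta$, this yields $\|\vartheta*\nu\|_{L^{1,\infty}(E)}\le4C_0W$. The claim now follows from~\eqref{eq:theta_nu}.
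\end{proof}

\section{Structure of the singular part}\label{sc:structure}

We now combine Lemma~\ref{lem:inverse} with Proposition~\ref{prop:mass}. The derivatives of the cut-off function do not enter the estimate, so no doubling property is needed and Euclidean balls suffice.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
\emph{Step 1.} Put $\lambda:=|\mu^s|$, $v:=\di\mu/\di|\mu|$ and $\mu_{j,\alpha}:=A_{j,\alpha}\cdot\mu-\sigma_{j,\alpha}$, so that $\sum_\alpha X^\alpha\mu_{j,\alpha}=0$. For $[\alpha]=m_j$, the density of $\mu_{j,\alpha}$ with respect to $\lambda$ is $p_{j,\alpha}:=A_{j,\alpha}\cdot v$. By the Besicovitch Differentiation Theorem, $\lambda$-almost every $x_0$ lies in $\supp\lambda$ and satisfies
\begin{equation}\label{eq:lebesgue}
  \lim_{r\downarrow0}
  \frac{|\mu_{j,\alpha}-p_{j,\alpha}(x_0)\lambda|(B(x_0,r))}{\lambda(B(x_0,r))}=0
  \qquad\text{whenever $[\alpha]=m_j$.}
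\end{equation}
Fix such a point and suppose that $v(x_0)\notin\Lambda(x_0)$. Then the operators
\[
  P_j:=\sum_{[\alpha]=m_j}p_{j,\alpha}(x_0)X^\alpha
\]
have no common null vector. Let $K_{j,\alpha}$ be the distributions from Lemma~\ref{lem:inverse}.

\emph{Step 2.} For small $r<1$ choose $\chi\in C_c^\infty(B(x_0,r);[0,1])$ with $\int\chi\dd\lambda\ge\frac12\lambda(B(x_0,r))$. Multiplying the equations by $\chi$ and using the Leibniz rule, we find
\[
  P_j(\chi\lambda)=\sum_{[\alpha]\le m_j}X^\alpha\omega_{j,\alpha},
\]
where all $\omega_{j,\alpha}$ are measures supported in $\supp\chi$ and
\[
  \omega_{j,\alpha}=\chi\,\bigl(p_{j,\alpha}(x_0)\lambda-\mu_{j,\alpha}\bigr)
  \qquad\text{if $[\alpha]=m_j$.}
\]
By Lemma~\ref{lem:inverse},
\[
  \chi\lambda-\sum_j\sum_{[\alpha]=m_j}\omega_{j,\alpha}*K_{j,\alpha}
  =\sum_j\sum_{[\alpha]<m_j}\omega_{j,\alpha}*K_{j,\alpha}\in L^1_\loc(G).
\]
Proposition~\ref{prop:mass} with $U=\overline{B(x_0,1)}$ gives
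\[
  \tfrac12\lambda(B(x_0,r))
  \le C\sum_j\sum_{[\alpha]=m_j}|\mu_{j,\alpha}-p_{j,\alpha}(x_0)\lambda|(B(x_0,r)),
\]
with $C$ independent of $r$. This contradicts~\eqref{eq:lebesgue}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FP}]
The polar of $\mu$ is $\pm1$. By Theorem~\ref{thm:structure} it suffices to show that $P:=Y_0-\sum a^{ik}Y_iY_k$ has no null vector if $(a^{ik})$ is constant and positive definite. Suppose that $\pi(P)w=0$. The operators $\pi(Y_i)$ are skew-symmetric, so
\[
  0=\operatorname{Re}\langle\pi(P)w,w\rangle
  =\sum_{i,k}a^{ik}\langle\pi(Y_k)w,\pi(Y_i)w\rangle .
\]
Thus $\pi(Y_i)w=0$ for $i\ge1$, and then also $\pi(Y_0)w=0$. Hence the whole Lie algebra annihilates $w$, that is, $w$ is an invariant vector. As $\pi$ is irreducible and non-trivial, $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rankone}, first assertion]
The measures $\mu_\alpha:=\partial^\alpha u$ satisfy the equations $\partial^\beta\mu_\alpha-\partial^\alpha\mu_\beta=0$ for $[\alpha]=[\beta]=m$. Let $v$ be the polar at a point where the conclusion of Theorem~\ref{thm:structure} holds. Then there is $\xi\ne0$ with $(\mathrm{i}\xi)^\beta v_\alpha=(\mathrm{i}\xi)^\alpha v_\beta$ for all $\alpha,\beta$. Choose $l$ with $\xi_l\neq0$, let $\beta:=k_le_l$, and put $b:=v_\beta/(\mathrm{i}\xi)^\beta$.
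\end{proof}

\section{Construction of singular measures}\label{sc:examples}

In this section $G=(\R^d,+)$ with weights $a_l$. We work on a torus $T=\R^d/(p_1\Z\times\dots\times p_d\Z)$ with normalized measure. For $\psi\in L^1(T)$ and $H\in C(T)$,
\begin{equation}\label{eq:mixing}
  \int_T\psi\,(H\circ\delta_N)\to\int_T\psi\int_TH
  \qquad\text{as the integer $N\to\infty$.}
\end{equation}
We call $h\in C^\infty(T)$ a \textbf{profile} if $\int h=0$, $\int h^2=1$ and $\int h^4\le16$. For every $\xi\ne0$, the function $\sqrt2\cos(\xi\cdot x)$ is a profile on a suitable torus.

\subsection{Riesz products}

We need a variant of the classical Riesz product in which the factors may change sign.

\begin{lemma}\label{lem:riesz}
Given profiles $h_k$, let $\nu_0:=1$ and
\[
  \nu_k:=\nu_{k-1}\,\bigl(1+k^{-1/2}h_k\circ\delta_{N_k}\bigr).
\]
If each integer $N_k$ is large enough, depending on $N_1,\ldots,N_{k-1}$, then $(\nu_k)$ is bounded in $L^1(T)$ and each of its weak* limit points is a non-zero singular measure.
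\end{lemma}

\begin{proof}
For all $y\in\R$ we have
\[
  |1+y|\le1+y+2y^4,\qquad |1+y|^{1/2}\le1+\frac y2-\frac{y^2}8+C|y|^3 .
\]
Put $\eps_k:=\int|\nu_k|^{1/2}$, $U_0:=T$, and $U_k:=\{|\nu_k|<\eps_k\}$ for $k\ge1$. By these inequalities and~\eqref{eq:mixing}, the following hold for all large $N_k$, with an absolute constant $C'$:
\begin{gather*}
  \Bigl|\int\nu_k-\int\nu_{k-1}\Bigr|\le2^{-k-1},\qquad
  \eps_k\le\Bigl(1-\frac1{8k}+\frac{C'}{k^{3/2}}\Bigr)\eps_{k-1},\\
  \int_{U_i}|\nu_k|\le\Bigl(1+\frac{32}{k^2}\Bigr)\int_{U_i}|\nu_{k-1}|+2^{-k}
  \qquad\text{for $0\le i<k$.}
\end{gather*}
The last estimate with $i=0$ gives boundedness in $L^1$. Let $\nu$ be a limit point. The first estimate gives $\nu(T)\ge1/2$. The second gives $\eps_k\to0$, and so $|T\setminus U_i|\le\eps_i^{1/2}\to0$. Since $U_i$ is open, the last estimate also gives
\[
  |\nu|(U_i)\le\sup_{k\ge i}\int_{U_i}|\nu_k|\le C(\eps_i+2^{-i})\to0 .
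\]
Hence $\nu^\ac=0$.
\end{proof}

\subsection{Optimality of the cones}

\begin{proposition}\label{prop:optimal}
Let $G=(\R^d,+)$, let the $A_{j,\alpha}$ be constant, and let $v\in\Lambda$. Then there is a singular measure $\nu\ne0$ such that $\mu=v\nu$ satisfies~\eqref{eq:system} with some $\sigma_{j,\alpha}$ as in Theorem~\ref{thm:structure}.
\end{proposition}

\begin{proof}
Let $P_j:=\sum_{[\alpha]=m_j}(A_{j,\alpha}\cdot v)\partial^\alpha$, and let $\xi\neq0$ be a common zero of the symbols $\hat P_j$. As the coefficients are real, $-\xi$ is a common zero too. We use Lemma~\ref{lem:riesz} with $h_k=\sqrt2\cos(\xi\cdot x)$. The terms of degree less than $m_j$ can be moved to the right-hand side, so we only need to consider $P_j\nu$.

If $\xi^\beta=0$ for all $\beta$ with $[\beta]=m_j$, then $P_j\nu=0$, because $\nu$ depends only on those $x_l$ for which $\xi_l\ne0$.

Otherwise fix $\beta$ with $[\beta]=m_j$ and $\xi^\beta\ne0$, and write $N=N_k$. The function $\nu_k-\nu_{k-1}$ is a combination of exponentials with frequencies $\zeta=\pm\delta_N\xi+\eta$. Here $\eta$ ranges over a finite set, and neither this set nor the coefficients depend on $N$. We have
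\[
  \hat P_j(\zeta)=N^{m_j}\hat P_j(\pm\xi+\delta_{1/N}\eta)=O(N^{m_j-1}),
  \qquad N^{-m_j}|\zeta^\beta|\to|\xi^\beta|\neq0 .
\]
So for large $N$ we can write $P_j(\nu_k-\nu_{k-1})=\partial^\beta g_k$ with $\|g_k\|_\infty\le2^{-k}$. Summing over $k$, we get $P_j\nu=\partial^\beta g$ with $g$ continuous.
\end{proof}

\begin{lemma}\label{lem:potential}
Let $\Bc$ be quasi-homogeneous of degree $m$ and let $v\in V$. Assume that for every $\eps>0$ there are $\varphi\in C^\infty(T;\R^n)$ and a profile $h$ with $\|\Bc\varphi-vh\|_{L^1}\le\eps$. Then there is a periodic map $u$ such that $\partial^\beta u$ is continuous for $[\beta]<m$, $\Bc u$ is a measure, and $\Bc^su=v\nu$ with a singular measure $\nu\ne0$.
\end{lemma}

\begin{proof}
Choose $\varphi_k,h_k$ for $\eps=2^{-k}$, let $\nu_k$ be as in Lemma~\ref{lem:riesz}, and set
\[
  u_k:=k^{-1/2}N_k^{-m}\,\nu_{k-1}\,(\varphi_k\circ\delta_{N_k}).
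\]
As $N_k\to\infty$, the derivatives $\partial^\beta u_k$ with $[\beta]<m$ tend to zero uniformly, and so does $\Bc u_k-k^{-1/2}\nu_{k-1}(\Bc\varphi_k)\circ\delta_{N_k}$. By~\eqref{eq:mixing} we can therefore also require that
\[
  \max_{[\beta]<m}\|\partial^\beta u_k\|_\infty\le2^{-k},\qquad
  \|\Bc u_k-v(\nu_k-\nu_{k-1})\|_{L^1}\le2^{-k}\bigl(1+\|\nu_{k-1}\|_{L^1}\bigr).
\]
Then $u:=\sum_ku_k$ satisfies $\Bc u-v\nu\in L^1(T;V)$, where $\nu$ is a limit point of $(\nu_k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rankone}, second assertion]
Let $v_\alpha=(\mathrm{i}\xi)^\alpha b$ be real and $v\ne0$, so that $\xi\neq0$. The map $\varphi:=\sqrt2\operatorname{Re}(b\,\mathrm{e}^{\mathrm{i}\xi\cdot x})$ satisfies $\nabla_a\varphi=v\sqrt2\cos(\xi\cdot x)$, and Lemma~\ref{lem:potential} applies. After a translation, $|\nu|(\Omega)>0$.
\end{proof}

\subsection{An example in three variables}\label{ssc:example}

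The operators $(\partial_t,\partial_x^2)$ and $(\partial_t,\partial_x\partial_y)$ have symbols $(\mathrm{i}\tau,-\xi^2)$ and $(\mathrm{i}\tau,-\xi\eta)$. In both cases, a real vector which is a complex multiple of the symbol lies on a coordinate axis. For the first operator these are the only singular directions, by Theorem~\ref{thm:rankone}. For the second one they are not.

\begin{proposition}\label{prop:example}
For every $c\ne0$ there is a function $u$ on $\R^3$ such that $u$, $\partial_xu$, $\partial_yu$ are continuous, $\partial_tu$ and $\partial_x\partial_yu$ are Radon measures, and
\[
  (\partial_x\partial_yu)^s=c\,(\partial_tu)^s\neq0 .
\]
\end{proposition}

\begin{proof}
We verify the assumption of Lemma~\ref{lem:potential} for $\Bc=(\partial_t,\partial_x\partial_y)$, the weights $(2,1,1)$, $v=(1,c)$ and $T=(\R/2\pi\Z)^3$. Constants may depend on $c$.

\emph{Step 1.} Let $R\ge2$ be an integer and let $F$ be the Fej\'er kernel with $\hat F(k)=(1-|k|/(2R))_+$. Let $\varphi$ be the real trigonometric polynomial with $t$-frequencies $\pm R$ that solves
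\[
  (\partial_x\partial_y-c\,\partial_t)\varphi=\cos(Rt)F(x)F(y).
\]
Then $g:=\partial_t\varphi$ has mean zero, and $\|\Bc\varphi-vg\|_{L^1}\le1$. Moreover $g=\operatorname{Re}(\mathrm{e}^{\mathrm{i}Rt}H(x,y))$ with
\[
  |\hat H(k,l)|=\frac{R\,\hat F(k)\hat F(l)}{|kl+\mathrm{i}cR|}.
\]
These coefficients are bounded below on the set $\{k,l\ge1,\ kl\le R\}$, so
\[
  \|g\|_{L^2}^2\ge C^{-1}R\log R .
\]
Next we use the Hardy--Littlewood inequality $\|\psi\|_{L^4}^4\le C\sum_k(1+|k|)^2|\hat\psi(k)|^4$ on the circle, see~\cite[Chapter~XII]{Zy}, first in $x$ and then in $y$. It gives
\[
  \|g\|_{L^4}^4\le C\sum_{|k|,|l|<2R}(1+|k|)^2(1+|l|)^2
  \min\Bigl\{1,\frac{R}{|kl|}\Bigr\}^4\le CR^3\log R .
\]
Indeed, the terms with $kl=0$ contribute at most $CR^3$, and for each $k\neq0$ the sum over $l\ne0$ is at most $CR^3/|k|$.

\emph{Step 2.} Let $M:=\lceil\|g\|_{L^4}^4/\|g\|_{L^2}^4\rceil$, let $y_1,\ldots,y_M$ be independent and uniformly distributed in $T$, and put
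\[
  \Phi:=\frac1{\sqrt M\,\|g\|_{L^2}}\sum_{i=1}^M\tau_{y_i}\varphi,
  \qquad h:=\partial_t\Phi .
\]
For every sample,
\[
  \|\Bc\Phi-vh\|_{L^1}\le\frac{\sqrt M}{\|g\|_{L^2}}
  \le\frac{\sqrt2\,\|g\|_{L^4}^2}{\|g\|_{L^2}^3}\le\frac C{\log R}.
\]
The expectation of $\int h^2$ is $1$, and that of $\int h^4$ is at most $3+\|g\|_{L^4}^4/(M\|g\|_{L^2}^4)\le4$. So some sample satisfies $\int h^2\ge\frac12+\frac18\int h^4$. For this sample $h/\|h\|_{L^2}$ is a profile, and the normalization increases the error by a factor of at most $\sqrt2$. It remains to take $R$ large.
\end{proof}

\section{Relaxation and lower semicontinuity}\label{sc:relax}

We turn to the proof of Theorem~\ref{thm:relax}, beginning with the lower bound. Let $u_j\to u$ with $\Bc^su_j=0$, and assume that $\int_\Omega f(\Bc u_j)\dd x$ has a finite limit. By~(ii), after passing to a subsequence,
\[
  f(\Bc u_j)\,\Lc^d\overset{*}{\rightharpoonup}\theta,\qquad
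  |\Bc u_j|\,\Lc^d\overset{*}{\rightharpoonup}\lambda
\]
for finite positive measures $\theta,\lambda$ on $\Omega$. The limit of the energies is at least $\theta(\Omega)$. So the inequality ``$\ge$'' in~\eqref{eq:relax} follows from the next two lemmas.

\subsection{The lower bound at regular points}

\begin{lemma}\label{lem:regular}
For $\Lc^d$-almost every $x_0\in\Omega$,
\[
  \frac{\di\theta}{\di\Lc^d}(x_0)\ge\Qc f\bigl(\Bc^\ac u(x_0)\bigr).
\]
\end{lemma}

\begin{proof}
Put $z:=\Bc^\ac u(x_0)$, and let $D_r\Subset\Omega$ be the open cube with center $x_0$ and side $r$, where $1/r\in\N$. Fix $t\in(0,1)$ and $\chi\in C_c^\infty(D_r;[0,1])$ with $\chi=1$ on $D_{tr}$. With mollifiers $\rho_\eps$, set
\[
  \varphi_j:=\chi\,(u_j-\rho_{1/j}*u).
\]
By~\eqref{eq:cutoff}, $\|\varphi_j\|_*\to0$ and, up to an error that tends to zero in $L^1(D_r)$,
\[
  |z+\Bc\varphi_j-\Bc u_j|\le(1-\chi)|\Bc u_j-z|+\chi\,|\rho_{1/j}*\Bc u-z| .
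\]
The $r$-periodic extensions of the $\varphi_j$ are test fields on $\T^d$. Hence~\eqref{eq:Qtest} gives
\[
  r^d\Qc f(z)\le\theta(\overline{D_r})
  +\ell\,(\lambda+|z|\Lc^d)(\overline{D_r}\setminus D_{tr})
  +\ell\,|\Bc u-z\Lc^d|(\overline{D_r}).
\]
Divide by $r^d$ and let $r\downarrow0$. At almost every $x_0$ we obtain
\[
  \Qc f(z)\le\frac{\di\theta}{\di\Lc^d}(x_0)
  +\ell\,(1-t^d)\Bigl(\frac{\di\lambda}{\di\Lc^d}(x_0)+|z|\Bigr).
\]
Now let $t\uparrow1$.
\end{proof}

\subsection{The lower bound at singular points}

The estimate that we need at singular points holds on every small ball.

\begin{lemma}\label{lem:singular}
For every ball $U\Subset\Omega$ of radius less than $1/2$,
\begin{equation}\label{eq:ball}
  (\Qc f)^\#\bigl(\Bc u(U)\bigr)\le\theta(U)+2\ell\,\lambda^\ac(U).
\end{equation}
Consequently,
\[
  \frac{\di\theta}{\di|\Bc^su|}\ge(\Qc f)^\#\Bigl(\frac{\di\Bc^su}{\di|\Bc^su|}\Bigr)
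  \qquad\text{$|\Bc^su|$-almost everywhere.}
\]
\end{lemma}

\begin{proof}
The second assertion follows from~\eqref{eq:ball} by differentiating with respect to $|\Bc^su|$, because $(\Qc f)^\#$ is continuous and positively $1$-homogeneous.

To prove~\eqref{eq:ball}, we regard $U$ as a subset of $\T^d$ and fix $\chi\in C_c^\infty(U;[0,1])$. Put
\[
  w_j:=\chi\Bc u_j,\qquad g_j:=\Bc(\chi u_j)-w_j,\qquad z:=\int\chi\dd\Bc u .
\]
Then $\int w_j\to z$. By~\eqref{eq:cutoff}, the functions $g_j$ converge in $L^1$ to some $g$, and $\|\chi u_j-\chi u\|_*\to0$.

\emph{Step 1: Test fields.} We apply Lemma~\ref{lem:translates} on $\T^d$, with $\vartheta=1$, to the singular measure $\chi\lambda^s$ and to the map whose components are $g$ and the lower-order terms of $\chi u$. For the resulting points $y_1,\ldots,y_N$ define
\[
  \Phi_{N,j}:=\sum_{i=1}^N\tau_{y_i}(\chi u_j)-N\int\chi u_j,
  \qquad W_{N,j}:=\sum_{i=1}^N\tau_{y_i}w_j .
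\]
Operators with constant coefficients commute with translations and with taking the mean. Therefore
\[
  N\int w_j+\Bc\Phi_{N,j}-W_{N,j}=\sum_{i=1}^N\tau_{y_i}g_j-N\int g_j ,
\]
and Lemma~\ref{lem:translates}~(i) yields
\begin{equation}\label{eq:fields}
  \limsup_{j\to\infty}\Bigl(\|\Phi_{N,j}\|_*+\|Nz+\Bc\Phi_{N,j}-W_{N,j}\|_{L^1}\Bigr)=o(N)
  \qquad\text{as $N\to\infty$.}
\end{equation}

\emph{Step 2: The energy of the sum.} Let $f_0:=f-f(0)$. For $z_1,\ldots,z_N\in V$ and any index $i_0$,
\[
  f_0\Bigl(\sum_iz_i\Bigr)\le f_0(z_{i_0})+\ell\sum_{i\ne i_0}|z_i|
  \le\sum_if_0(z_i)+2\ell\sum_{i\ne i_0}|z_i| .
\]
Averaging over $i_0$ with weights $\zeta_i\ge0$, $\sum_i\zeta_i=1$, we get
\begin{equation}\label{eq:additive}
  f_0\Bigl(\sum_iz_i\Bigr)\le\sum_if_0(z_i)+2\ell\sum_i(1-\zeta_i)|z_i| .
\end{equation}

The measures $\tau_{y_i}(\chi\lambda^s)$ are mutually singular. Up to a total mass of at most one, they are therefore carried by pairwise disjoint compact sets $E_i$. Let $(\zeta_i)$ be a continuous partition of unity on $\T^d$ with $\zeta_i=1$ on $E_i$. Since $|w_j|\Lc^d\overset{*}{\rightharpoonup}\chi\lambda$,
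\[
  \lim_{j\to\infty}\sum_i\int(1-\zeta_i)\,|\tau_{y_i}w_j|\dd x\le1+N\lambda^\ac(U).
\]
So~\eqref{eq:additive} implies
\begin{equation}\label{eq:energy}
\begin{aligned}
  &\limsup_{j\to\infty}\int_{\T^d}f(W_{N,j})\dd x\\
  &\qquad\le f(0)+2\ell+N\Bigl(\limsup_{j\to\infty}\int_{\T^d}f_0(w_j)\dd x+2\ell\,\lambda^\ac(U)\Bigr).
\end{aligned}
\end{equation}

\emph{Step 3: Conclusion.} For each $N$, choose $j(N)$ so large that the quantities estimated in~\eqref{eq:fields} and~\eqref{eq:energy} exceed their upper limits by at most one. Lemma~\ref{lem:recession}, applied to $\Phi_{N,j(N)}$, gives
\[
  (\Qc f)^\#(z)\le\limsup_{j\to\infty}\int f_0(\chi\Bc u_j)\dd x+2\ell\,\lambda^\ac(U).
\]
Since $f\ge0$ is $\ell$-Lipschitz,
\[
  f_0(sw)\le sf(w)+2\ell\min\{s,1-s\}\,|w|
  \qquad\text{for $s\in[0,1]$, $w\in V$.}
\]
To see this, compare $f(sw)$ with $f(0)$ if $s\le1/2$, and with $f(w)$ if $s\ge1/2$. Hence
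\[
  (\Qc f)^\#\Bigl(\int\chi\dd\Bc u\Bigr)
  \le\int\chi\dd\theta+2\ell\int\min\{\chi,1-\chi\}\dd\lambda+2\ell\,\lambda^\ac(U).
\]
Letting $\chi$ tend pointwise to the characteristic function of $U$, we arrive at~\eqref{eq:ball}.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
It remains to show ``$\le$'' in~\eqref{eq:relax}.

\emph{Step 1.} Assume first that $\Bc^su=0$, and let $\eps>0$. Choose finitely many disjoint open cubes $D_i\Subset\Omega$ and vectors $z_i\in V$ with
\[
  \sum_i\int_{D_i}|\Bc u-z_i|\dd x+\int_{\Omega\setminus\bigcup_iD_i}f(\Bc u)\dd x\le\eps .
\]
Fix one of these cubes $D$, with vector $z$. Take smooth periodic $\varphi_j$ with $\|\varphi_j\|_*\to0$ and $\int_{\T^d}f(z+\Bc\varphi_j)\to\Qc f(z)$. By~(ii), $M:=\sup_j\|\Bc\varphi_j\|_{L^1}$ is finite. Choose $\chi\in C_c^\infty(D;[0,1])$ with $\ell M\int_D(1-\chi)\le\eps|D|$.

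The mean over $y\in\T^d$ of
\[
  \int_Df(z+\tau_y\Bc\varphi_j)+\ell\,(1-\chi)\,|\tau_y\Bc\varphi_j|\dd x
\]
is at most $|D|\bigl(\int_{\T^d}f(z+\Bc\varphi_j)+\eps\bigr)$. Let $y_j$ be a point at which this integral does not exceed its mean, and put $\psi_j:=\chi\,\tau_{y_j}\varphi_j$. By~\eqref{eq:cutoff}, $\|\psi_j\|_*\to0$ and
\[
  \limsup_{j\to\infty}\int_Df(\Bc u+\Bc\psi_j)\dd x
  \le|D|\,(\Qc f(z)+\eps)+\ell\int_D|\Bc u-z|\dd x .
\]
Adding these perturbations to $u$ in all cubes, we find
\[
  \overline{\Fc}(u)\le\int_\Omega\Qc f(\Bc u)\dd x+(|\Omega|+2\ell+1)\,\eps .
\]

\emph{Step 2.} For general $u$, let $(\chi_i)\subset C_c^\infty(\Omega;[0,1])$ be a locally finite partition of unity, and set
\[
  u_j:=\sum_i\rho_{\eps_{ij}}*(\chi_iu),\qquad
  s_j:=\sum_i\rho_{\eps_{ij}}*(\chi_i\Bc^su).
\]
The functions $\Bc(\chi_iu)-\chi_i\Bc^su$ are integrable and add up to $\Bc^\ac u$. So we can choose $\eps_{ij}\le1/j$ so small that the sums are locally finite in $\Omega$, uniformly in $j$, and
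\[
  \|u_j-u\|_*+\|\Bc u_j-\Bc^\ac u-s_j\|_{L^1(\Omega)}\to0 .
\]
Then $s_j\to0$ in measure, by Section~\ref{ssc:measures}. Moreover $s_j\Lc^d\overset{*}{\rightharpoonup}\Bc^su$ and $\|s_j\|_{L^1}\le|\Bc^su|(\Omega)$. With $h:=\Qc f$, Reshetnyak's Continuity Theorem gives
\[
  \int_\Omega h^\#(s_j)\dd x\to\int_\Omega h^\#\Bigl(\frac{\di\Bc^su}{\di|\Bc^su|}\Bigr)\dd|\Bc^su| .
\]

As $h$ is Lipschitz, for each $\eps>0$ there is $C_\eps$ with $h\le h^\#+\eps|\cdot|+C_\eps$. Comparing $h(z+s)$ with $h(z)$ and with $h(s)$, and using $h\ge0$, we obtain
\[
  h(z+s)\le h(z)+h^\#(s)+\eps|s|+\min\bigl\{\ell|s|,\ C_\eps+\ell|z|\bigr\}.
\]
Take $z=\Bc^\ac u$ and $s=s_j$. The integral of the minimum tends to zero by dominated convergence. Since $\eps$ is arbitrary, $\limsup_j\int_\Omega h(\Bc u_j)\dd x$ is at most the right-hand side of~\eqref{eq:relax}.

Finally, $\overline{\Fc}$ is lower semicontinuous, because the convergence in $\BV^\Bc(\Omega)$ is metrizable. Applying Step~1 to each $u_j$ finishes the proof.
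\end{proof}

For mixed gradients this gives a characterization of lower semicontinuity, for all orders $k_1,\ldots,k_d$.

\begin{corollary}[Lower semicontinuity for mixed smoothness]\label{cor:lsc}
Let $f\ge0$ satisfy (i) and (ii) of Theorem~\ref{thm:relax}, and let $\Bc=\nabla_a$. On the set of all $u\in L^1_\loc(\Omega;\R^n)$ for which $\Bc u$ is a finite measure, the functional
\[
  \Fc(u):=\int_\Omega f(\Bc^\ac u)\dd x
  +\int_\Omega f^\#\Bigl(\frac{\di\Bc^su}{\di|\Bc^su|}\Bigr)\dd|\Bc^su|
\]
is lower semicontinuous with respect to $L^1_\loc$-convergence if and only if
\[
  f(z)\le\int_{\T^d}f(z+\nabla_a\varphi)\dd x
  \qquad\text{for all $z\in V$, $\varphi\in C^\infty(\T^d;\R^n)$.}
\]
\end{corollary}

\begin{proof}
By~\eqref{eq:Qhom}, the condition says that $f=\Qc f$. If it holds, then $\Fc=\overline{\Fc}$. By~(ii) and Lemma~\ref{lem:lower_order}, an $L^1_\loc$-convergent sequence of bounded energy converges in $\BV^\Bc(\Omega)$. So $\Fc$ is lower semicontinuous.

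Conversely, if $\Fc$ is lower semicontinuous, then $\Fc\le\overline{\Fc}$. Every $z\in V$ is the mixed gradient of a polynomial, and evaluating at this polynomial gives $f(z)\le\Qc f(z)$.
\end{proof}

\section{Concluding remarks}\label{sc:remarks}

We have shown that the cone in Theorem~\ref{thm:structure} is optimal only for $G=(\R^d,+)$, and the examples of Proposition~\ref{prop:optimal} make use of the right-hand side in~\eqref{eq:system}. We make no claim of optimality for non-abelian groups or for solutions with zero right-hand side.

If $\Bc$ is not quasi-homogeneous, we do not know whether Theorem~\ref{thm:relax} remains true when $f^\infty$ does not exist. It would be enough to prove Lemma~\ref{lem:recession} in that case.

Finally, Theorem~\ref{thm:structure} can be applied to the compatibility conditions for $\Bc u$ with every choice of weights, and each choice restricts the polar of $\Bc^su$. For mixed gradients a single choice gives the exact answer. By Proposition~\ref{prop:example}, the answer for a general operator cannot be read off from the real vectors in the range of its symbol. We do not know whether all choices of weights together determine it.

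\end{document}
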